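\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Gap}{\mathsf{GapCSP}}
\newcommand{\Fut}{\mathsf{Fut}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\pmone}{\{-1,1\}}

\title{Streaming versus Sketching for Constraint Satisfaction Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A streaming algorithm for a constraint satisfaction problem reads the constraints once and estimates the optimum. It is a \emph{sketching} algorithm if its memory states can be merged. Chou, Golovnev, Sudan and Velusamy determined which approximations sketches achieve in $o(\sqrt n)$ space, and left open whether general streaming algorithms do any better.

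We show that they do. For clustering a graph with $q$ edge colors, the best ratio in this range of space is $\Theta(1/q)$ for sketching and $\Theta(1/\log q)$ for streaming. We also show that they do no better on any symmetric Boolean predicate, or on monarchy of arity at least five. In particular, $2/9$ is the optimal streaming ratio for Max-3AND. This proves two conjectures recorded by Singer. All our streaming lower bounds come from a measure on tuples of biases, resembling that of Khot, Tulsiani and Worah, where the biases may change along the stream.
\end{abstract}

\section{Introduction}

Let $\cF$ be a finite family of predicates $f:\Sigma^k\to\{0,1\}$. An instance of CSP$(\cF)$ is a list of constraints on $n$ variables, each applying a member of $\cF$ to $k$ of them. In the streaming model the list arrives in an adversarial order and is read once. The task is to estimate the largest fraction of constraints that one assignment can satisfy, using little memory. An algorithm is a \emph{sketching algorithm} if its state on a concatenation of two lists can be computed from its states on the two lists.

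Kapralov, Khanna and Sudan \cite{KKS} showed that any non-trivial approximation of Max-Cut needs $\Omega(\sqrt n)$ space. Guruswami, Velingker and Velusamy \cite{GVV} gave a non-trivial sketch of logarithmic size for Max-DiCut, and Chou, Golovnev and Velusamy \cite{CGV} found the optimal ratio $4/9$. Chou, Golovnev, Sudan and Velusamy \cite{CGSV} then located, for every $\cF$, the threshold at which sketches go from polylogarithmic size to size $\Omega(\sqrt n)$. A different threshold, the integrality gap of the basic linear program, has recently been shown to mark the passage to linear space \cite{STV,FMW,ABF}.

The lower bound of \cite{CGSV} is for sketches. It extends to all streaming algorithms under an extra hypothesis, which covers $k=|\Sigma|=2$ and predicates supporting a one-wise uniform distribution. An early version of that work claimed the extension for all Boolean predicates and was withdrawn. Whether streaming algorithms can outperform sketches on some CSP has been open since; see \cite[Section 6]{Singer} and \cite[Section 1.1]{STV}. Separations were known for other tasks, such as counting triangles \cite{KKP,KP}.

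The question was open even for Max-3AND. Boyland, Hwang, Prasad, Singer and Velusamy \cite{BHP} showed that its sketching ratio is $2/9$, and that the method of \cite{CGSV} rules out streaming ratios above roughly $0.236$ but cannot reach $2/9$. Singer \cite{Singer} reports an observation of Saxena that a streaming algorithm does distinguish the instances that fool sketches. He nevertheless conjectures, following \cite{BHP}, that $2/9$ is optimal for streaming. He makes the same conjecture for the approximation resistance of monarchy, which is known for sketches \cite{CGSSV}.

\subsubsection*{Separating Streaming from Sketching}

We answer the general question with a natural example. In \emph{$q$-colored clustering} \cite{Angel}, each edge of a graph has one of $q$ colors. We must color the vertices, and an edge is satisfied if both endpoints receive its color. Using the most popular color everywhere satisfies a $1/q$ fraction of the edges. We show that sketches of size $o(\sqrt n)$ cannot achieve a ratio above $2/(q-1)$, whereas a streaming algorithm achieves $\Omega(1/\log q)$ in space $O_q(\log n)$. The latter ratio is optimal, up to a constant factor, in $o(\sqrt n)$ space. A second example is approximation resistant for sketches and yet approximable by a logarithmic-space streaming algorithm.

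\subsubsection*{Results for Boolean Predicates}

For symmetric Boolean predicates applied to literals, the answer is the opposite. We show that every sketching lower bound of \cite{CGSV} for such a predicate holds for all streaming algorithms. This determines the streaming ratio of Max-$k$AND for every $k$. We also show that monarchy, which is not symmetric, is approximation resistant for $k\ge5$. These results prove Conjectures 6 and 7 of \cite{Singer}.

\subsubsection*{Hard Measures on Bias Trees}

Our streaming lower bounds have a parallel in an idea of Khot, Tulsiani and Worah \cite{KTW}: hardness can be certified by a measure on the local moments of a constraint, with no reference to a constraint hypergraph. In their linear programming gaps, the variables are sorted into layers by bias. A constraint is made by sampling a tuple of biases from the measure and taking a random variable from each of the corresponding layers. An assignment then matters only through its averages on layers. Soundness becomes a statement about one rounding function $\psi$, whose Fourier terms are arranged to cancel. We use the following measures, which resemble theirs.

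\begin{definition}\label{def:tree}
A \emph{bias tree} consists of a finite set $\Omega$ of \emph{labels}, a distribution $\pi$ on $\Omega$ with full support, and a family $\cT$ of non-empty subsets of $\Omega$, called \emph{nodes}, any two of which are nested or disjoint. Write $\pi_y$ for $\pi$ conditioned on the node $y$.

Let $\Lambda$ be a probability measure on $\cF\times\cT^k$. A \emph{coupling of $\Lambda$} is a distribution $\Gamma$ of triples $(f,y,\omega)\in\cF\times\cT^k\times\Omega^k$ such that $(f,y)\sim\Lambda$ and, given $(f,y)$, each $\omega_i$ has distribution $\pi_{y_i}$. Its value is
\[
\val(\Gamma):=\max_\psi\ \E_{(f,y,\omega)\sim\Gamma}\big[f(\psi(\omega_1),\dots,\psi(\omega_k))\big].
\]
Here $\psi$ maps labels to distributions on $\Sigma$, and the $k$ arguments of $f$ are sampled independently from the distributions $\psi(\omega_i)$.
\end{definition}

We prove that streaming algorithms cannot separate the values of two couplings of the same measure. The setting of \cite{KTW} corresponds to disjoint nodes, one for each bias, with a label recording a bias and a value. One coupling comes from the local distributions of the linear program and the other is the product coupling. We allow both couplings to be arbitrary, and we allow a variable to pass through a nested sequence of nodes.

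One case remains open. Our separations use large alphabets, and our Boolean lower bound needs all the biases other than $\pm1$ to have the same magnitude. We do not know whether streaming and sketching agree for every Boolean predicate.

\subsection{Overview of the Proof Techniques}

A streaming algorithm can sample a constraint and then watch everything that later happens to its variables, as in \cite{AMS,CJMM}. The natural notion of bias is therefore the distribution of a variable's hidden label \emph{given the rest of the stream}. As time passes, less of the stream remains, and the node describing this information grows. We give the algorithm the current node of every variable for free. Two couplings then differ only in the correlations between two or more labels, and a memory of $o(\sqrt n)$ bits knows too little about these.

The difficulty is that a general measure $\Lambda$ is not compatible with any order in time. It may pair a variable that is early in its life with one that is late. It is easy to introduce generations of variables, but an assignment can then treat the generations differently, and soundness is lost. We run the life cycle at $M$ widely separated speeds, and draw each variable of a constraint from a random speed. An assignment to short-lived variables can adapt to the state of the long-lived ones, but not the other way around. Its effect is thus an average of $M$ martingale differences, which is small. So the order of the stream can be ignored, much as the hypergraph is ignored in \cite{KTW}. The use of many scales is reminiscent of the gap instances for ordering problems in \cite{GMR}.

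For Max-3AND we need every literal to look true with probability exactly $2/3$, given the future. Let the occurrences of a variable come in runs of alternating sign, each half as long as the one before, and let the first run have the correct sign. If the lengths of first runs are spread over many scales, an observer of the future cannot tell how many runs have passed. The probability of being in a correct run is $\frac12+\frac18+\frac1{32}+\dots=\frac23$.

\subsubsection*{The Algorithm}
Suppose that at some vertex the color of an edge is rare among the later edges. Discarding all such edges costs the optimum little. Suppose instead that most edges have colors that are frequent at both ends. Then correlated rounding \cite{KT} gives a good coloring. We apply this test $\log q$ times to the surviving edges, doubling the required frequency each time. This resembles the peeling algorithm of Parnas and Ron \cite{PR}, except that each test looks only at later edges.

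\section{Preliminaries and Our Results}

\subsection{Constraint Satisfaction Problems and Streams}

Throughout, $k\ge2$. An instance $\Phi$ is a sequence of $m\ge1$ constraints $(f,v_1,\dots,v_k)$, with $f\in\cF$ and distinct $v_1,\dots,v_k\in[n]$. Constraints may repeat. Let $\opt(\Phi)$ be the largest fraction satisfied by an assignment. The problem $\Gap(\cF)_{c,s}$ is to distinguish $\opt(\Phi)\ge c$ from $\opt(\Phi)\le s$. An algorithm has \emph{ratio} $\alpha$ if it outputs a number in $[\alpha\,\opt(\Phi),\opt(\Phi)]$. Such an algorithm solves $\Gap(\cF)_{c,s}$ whenever $\alpha c>s$.

Algorithms are randomized, make one pass, and succeed with probability at least $2/3$. Space is measured in bits, and upper bounds assume $m\le n^{O(1)}$. Let $\rho(\cF)=\inf_\Phi\opt(\Phi)$. We call $\cF$ \emph{approximation resistant} for a class of algorithms if, for every $\eps>0$, they need $\Omega(\sqrt n)$ space for $\Gap(\cF)_{1-\eps,\rho(\cF)+\eps}$.

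For $f:\pmone^k\to\{0,1\}$, with $+1$ meaning true, $\cF_f$ denotes the family of predicates $f(b_1x_1,\dots,b_kx_k)$, $b\in\pmone^k$. We identify $f$ with its multilinear extension to $[-1,1]^k$, which is $1$-Lipschitz in each argument.

\subsection{The Sketching Threshold}

\begin{definition}
A \emph{$(c,s)$-pair} for $\cF$ consists of distributions $\cD^Y,\cD^N$ of $(f,a)\in\cF\times\Sigma^k$ such that:
\begin{itemize}
\item for each $i$, the distribution of $(f,a_i)$ is the same under both;
\item $\E_{\cD^Y}[f(a)]\ge c$;
\item $\E_{\cD^N}[f(\psi(a_1),\dots,\psi(a_k))]\le s$ for every map $\psi$ from $\Sigma$ to distributions on $\Sigma$, the arguments being sampled independently.
\end{itemize}
\end{definition}

\begin{theorem}[\cite{CGSV}]\label{thm:cgsv}
Let $0\le s<c\le1$. If $\cF$ has no $(c,s)$-pair, then a linear sketch of size $O(\log^3n)$ solves $\Gap(\cF)_{c,s}$. If it has one, then for every $\eps>0$, every sketching algorithm for $\Gap(\cF)_{c-\eps,s+\eps}$ needs $\Omega(\sqrt n)$ space.
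\end{theorem}

\subsection{A Consequence of Hypercontractivity}

The next lemma is a form of the level inequality used for one-way lower bounds in \cite{GKKRW,KKS}.

\begin{lemma}\label{lem:level}
Let $j\ge2$, and let $V_1,\dots,V_j$ be disjoint sets of size at most $N$. Let $(\xi_v)$ be independent mean-zero random variables in $[-1,1]$, indexed by their union. For every event $A$ of probability $e^{-h}$,
\[
\sum_{v\in V_1\times\dots\times V_j}\E[\xi_{v_1}\cdots\xi_{v_j}\mid A]^2\ \le\ e^2(h+2)^2N^{j-2}.
\]
\end{lemma}
\begin{proof}
Let $a_v$ be the conditional expectation in the sum. Put $H(\xi)=\sum_va_v\xi_{v_1}\cdots\xi_{v_j}$ and $p=h+2$. Round each $\xi_v$ independently to a sign with conditional mean $\xi_v$. These signs are independent and uniform, and $H(\xi)$ is the conditional expectation of $H$ at the signs. Jensen's inequality and Bonami's inequality \cite[Theorem 9.21]{OD} give $\|H(\xi)\|_p\le p^{j/2}\|a\|_2$. By H\"older's inequality,
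\[
\|a\|_2^2=\E[H\mid A]\le e^{h/p}\|H\|_p\le e\,p^{j/2}\|a\|_2 .
\]
So $\|a\|_2^2\le e^2p^j$, which suffices if $p\le N$. If $p>N$, use $\|a\|_2^2\le N^j$.
\end{proof}

\subsection{Our Results}

All the streaming lower bounds follow from one theorem, proved in Section~\ref{sec:tree}.

\begin{theorem}\label{thm:tree}
Suppose a measure $\Lambda$ as in Definition~\ref{def:tree} has couplings $\Gamma^Y,\Gamma^N$ with $\val(\Gamma^Y)\ge c$ and $\val(\Gamma^N)\le s$. Then for every $\eps>0$, every streaming algorithm for $\Gap(\cF)_{c-\eps,s+\eps}$ needs $\Omega(\sqrt n)$ space.
\end{theorem}

The problem of $q$-colored clustering is the CSP with $\Sigma=[q]$ and predicates $f_\sigma(x_1,x_2)=\one[x_1=x_2=\sigma]$ for $\sigma\in[q]$. The two separations are proved in Section~\ref{sec:sep}.

\begin{theorem}\label{thm:cluster}
For $q$-colored clustering with $q\ge2$, the following hold.
\begin{enumerate}
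\item A streaming algorithm with $O_q(\log n)$ space has ratio $1/(96(4\lceil\log_2q\rceil+1))$.
\item Every streaming algorithm with a fixed ratio above $2/\lfloor\log_2q\rfloor$ needs $\Omega(\sqrt n)$ space.
\item Every sketching algorithm with a fixed ratio above $2/(q-1)$ needs $\Omega(\sqrt n)$ space.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:resist}
There is a family $\cF$ of binary predicates with $\rho(\cF)=10^{-8}$ that is approximation resistant for sketching, while a streaming algorithm solves $\Gap(\cF)_{1/2,\,2\cdot10^{-7}}$ in $O(\log n)$ space.
\end{theorem}

The Boolean results are proved in Section~\ref{sec:bool}.

\begin{theorem}\label{thm:sym}
Let $f:\pmone^k\to\{0,1\}$ be symmetric, or just invariant under a transitive group of permutations of its arguments. If $\cF_f$ has a $(c,s)$-pair, then for every $\eps>0$, every streaming algorithm for $\Gap(\cF_f)_{c-\eps,s+\eps}$ needs $\Omega(\sqrt n)$ space.
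\end{theorem}

Let $\alpha_k=2^{1-k}(1-k^{-2})^{(k-1)/2}$ for odd $k$, and $\alpha_k=2\alpha_{k+1}$ for even $k$. It is shown in \cite{BHP} that $\alpha_k$ is the infimum of $s/c$ over $(c,s)$-pairs for Max-$k$AND, and that sketches of polylogarithmic size achieve every smaller ratio. Hence:

\begin{corollary}
Every streaming algorithm for Max-$k$AND with a fixed ratio above $\alpha_k$ needs $\Omega(\sqrt n)$ space, and $\alpha_k$ cannot be lowered. In particular the optimal ratio for Max-3AND is $2/9$.
\end{corollary}

\begin{theorem}\label{thm:mon}
For $k\ge5$, the monarchy predicate $(x_2\wedge\dots\wedge x_k)\vee(x_1\wedge(x_2\vee\dots\vee x_k))$, applied to literals, is approximation resistant for streaming algorithms.
\end{theorem}

\section{Proof of the Bias Tree Theorem}\label{sec:tree}

We turn each coupling $\Gamma$ of $\Lambda$ into a random stream. We show that its optimum is close to $\val(\Gamma)$, and that a small memory cannot tell it from the stream of the product coupling. Hidden constants depend on $\cF$, the tree, $\Lambda$ and the couplings.

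\subsection{The Hard Streams}

Let $L=\max(|\Omega|,2)$. For $\ell\in[L]$, let $\cP_\ell$ be the partition of $\Omega$ into the maximal nodes of size at most $\ell$, together with singletons for the labels not covered. Then $\cP_\ell$ refines $\cP_{\ell+1}$, and every node $y$ is a cell of $\cP_{|y|}$.

For $(f,y)$ in the support of $\Lambda$, define two functions on $\Omega^k$:
\[
g_{f,y}(\omega)=\frac{\Gamma(\omega\mid f,y)}{\prod_i\pi(\omega_i)},
\qquad
g^0_{y}(\omega)=\prod_i\frac{\one[\omega_i\in y_i]}{\pi(y_i)}.
\]
The second is what the first becomes for the \emph{product coupling} $\Gamma^0$, in which the $\omega_i$ are independent given $(f,y)$. Both vanish outside $\prod_iy_i$. Put $\gamma=\frac12(\min_\omega\pi(\omega))^k$, so that $\gamma g$ and $\gamma g^0$ are at most $1/2$. Since $\Gamma$ has the prescribed marginals,
\begin{equation}\label{eq:marg}
\E_{\omega\sim\pi_{y_1}\times\dots\times\pi_{y_k}}\big[g_{f,y}(\omega)-g^0_y(\omega)\ \big|\ \omega_i\big]=0
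\qquad\text{for every }i\in[k].
\end{equation}

The construction uses constants $M\ge k$ and $\Delta$, and a growing parameter $N$. For each string $u$ over $[L]$ of length less than $M$, there is a block $B_u$ of $N$ variables. There are at most $L^MN$ variables in total. Each variable $v$ gets an independent label $\omega(v)\sim\pi$.

The stream has one \emph{epoch} for each $\tau\in[L]^M$, in lexicographic order. Write $\tau_{<d}=(\tau_1,\dots,\tau_{d-1})$. Epoch $\tau$ consists of $\Delta N$ steps of the following form, each with fresh randomness.
\begin{enumerate}
\item Sample $(f,y)\sim\Lambda$, and a uniform tuple $d=(d_1,\dots,d_k)$ of distinct elements of $[M]$.
\item For each $i$, sample $v_i$ uniformly from the block $B_{\tau_{<d_i}}$.
\item If $\tau_{d_i}=|y_i|$ for all $i$, emit the constraint $(f,v_1,\dots,v_k)$ with probability $\gamma\, g_{f,y}(\omega(v_1),\dots,\omega(v_k))$. Otherwise emit nothing.
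\end{enumerate}
The $v_i$ lie in different blocks, so they are distinct. Call the resulting instance $\Phi_\Gamma$. Let $T=\Delta L^MN$ be the number of steps.

\subsection{Completeness and Soundness}

Let $\Psi=(\psi_u)$ give one rounding function for each block. Write $\psi_u(\omega,\sigma)$ for the probability of $\sigma$ under $\psi_u(\omega)$. With $\tau$ uniform and $d$ as in step 1, define
\[
U(\Psi)=\E_{\tau,d}\ \E_{(f,y,\omega)\sim\Gamma}\ \sum_{\sigma\in\Sigma^k}f(\sigma)\prod_{i=1}^k
\Big(L\cdot\one[\tau_{d_i}=|y_i|]\cdot\psi_{\tau_{<d_i}}(\omega_i,\sigma_i)\Big).
\]

\begin{claim}\label{clm:scales}
If all the $\psi_u$ equal $\psi$, then $U(\Psi)=\E_\Gamma[f(\psi(\omega_1),\dots,\psi(\omega_k))]$. For every $\Psi$, we have $U(\Psi)\le\val(\Gamma)+O(M^{-1/2})$.
\end{claim}
\begin{proof}
The first statement holds because the digits $\tau_{d_1},\dots,\tau_{d_k}$ are independent and uniform.

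For the second, the sum over $\sigma$ is at most $L^k$. So making $d_1,\dots,d_k$ independent changes $U$ by at most $k^2L^k/M$. The expectation over $d$ then factors, and the $i$th factor becomes $A_\tau(|y_i|,\omega_i,\sigma_i)$, where
\[
A_\tau(\ell,\omega,\sigma)=\frac1M\sum_{j=1}^M L\cdot\one[\tau_j=\ell]\cdot\psi_{\tau_{<j}}(\omega,\sigma).
\]
Let $\bar\psi_\tau=\frac1M\sum_j\psi_{\tau_{<j}}$, which is a rounding function. For fixed $\ell,\omega,\sigma$,
\[
A_\tau(\ell,\omega,\sigma)-\bar\psi_\tau(\omega,\sigma)=\frac1M\sum_{j=1}^M\big(L\cdot\one[\tau_j=\ell]-1\big)\psi_{\tau_{<j}}(\omega,\sigma).
\]
The $j$th term has mean zero given $\tau_{<j}$, and second moment at most $L$. Hence the left side has expected absolute value at most $\sqrt{L/M}$. Both quantities lie in $[0,L]$, so replacing the $k$ factors $A_\tau$ by $\bar\psi_\tau$ costs at most $k|\Sigma|^kL^{k-1}\sqrt{L/M}$. What remains is $\E_\tau\E_\Gamma[f(\bar\psi_\tau(\omega_1),\dots,\bar\psi_\tau(\omega_k))]$, which is at most $\val(\Gamma)$.
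\end{proof}

\begin{lemma}\label{lem:value}
Let $\eps>0$. If $M$ and then $\Delta$ are large enough constants, then $|\opt(\Phi_\Gamma)-\val(\Gamma)|\le\eps$ with probability $1-o(1)$ as $N\to\infty$.
\end{lemma}
\begin{proof}
With probability $1-o(1)$, each label $\omega$ occurs $(1\pm o(1))\pi(\omega)N$ times in each block. Fix such labels, and put $m_0=\gamma L^{-k}T$.

For an assignment $x$, let $\psi_u(\omega)$ be the distribution of $x_v$ for a uniform $v\in B_u$ with label $\omega$. A uniform $v\in B_u$ has label $\omega$ and value $\sigma$ with probability $(1\pm o(1))\pi(\omega)\psi_u(\omega,\sigma)$. The factors $\pi(\omega_i)$ cancel the denominator of $g$. So the expected number of emitted constraints that $x$ satisfies is $(1\pm o(1))\,m_0\,U(\Psi)$, uniformly in $x$. The same computation with $f(\sigma)$ replaced by $1$ shows that the expected number of emitted constraints is $(1\pm o(1))m_0$.

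Each of these counts is a sum of $T$ independent indicators. By Hoeffding's inequality, it is more than $\eta m_0$ from its mean with probability at most $2\exp(-2\eta^2\gamma^2L^{-2k}\Delta L^MN)$. There are at most $|\Sigma|^{L^MN}$ assignments. So for any fixed $\eta>0$ and large enough $\Delta$, with probability $1-o(1)$, every $x$ satisfies a fraction $U(\Psi)\pm O(\eta)$ of the constraints.

The second part of Claim~\ref{clm:scales} now gives the upper bound on $\opt(\Phi_\Gamma)$. For the lower bound, take $\psi$ attaining $\val(\Gamma)$, choose $x$ so that every $\psi_u$ is within $o(1)$ of $\psi$, and use the first part.
\end{proof}

\subsection{Indistinguishability}

\begin{lemma}\label{lem:kl}
Fix $M$ and $\Delta$. For any streaming algorithm with space $S$, the probabilities of accepting $\Phi_\Gamma$ and $\Phi_{\Gamma^0}$ differ by $O((S+1)/\sqrt N)$.
\end{lemma}
\begin{proof}
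Fix the random bits that the algorithm uses at each step, and let $X_t$ be its state after $t$ steps.

We first define side information $Z_\tau$ for epoch $\tau$. Consider a variable $v\in B_u$, where $u$ has length $j-1$. If $\tau_{<j}$ precedes $u$, then $Z_\tau$ records $\omega(v)$. If $\tau_{<j}=u$, it records the cell of $\cP_{\tau_j}$ containing $\omega(v)$. If $\tau_{<j}$ follows $u$, it records nothing about $v$. The prefix $\tau_{<j}$ never decreases, and $\tau_j$ never decreases while the prefix is constant. So the side information of any epoch is a function of that of any earlier epoch. Given $Z_\tau$, the labels are independent, and each has distribution $\pi$ conditioned on what is recorded.

Let $Z^t$ be the side information for the epoch containing step $t$, and let $Z^{T+1}$ be empty. Let $P_t$ and $Q_t$ be the laws of $(X_{t-1},Z^t)$ for $\Gamma$ and for $\Gamma^0$. Then $P_1=Q_1$. Let $E_t$ consist of the choices $(f,y,d,v)$ in step $t$, and the bit saying whether a constraint is emitted. The pair $(X_t,Z^{t+1})$ is a function of $(X_{t-1},Z^t,E_t)$. By data processing and the chain rule,
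\begin{equation}\label{eq:chain}
\KL(P_{t+1}\|Q_{t+1})\le\KL(P_t\|Q_t)+\E_{(x,z)\sim P_t}[\kappa(x,z)],
\end{equation}
where $\kappa(x,z)$ is the divergence between the two laws of $E_t$ given $X_{t-1}=x$ and $Z^t=z$.

In both streams $(f,y,d,v)$ is independent of the past and has the same law, so only the emission bit contributes. The bit is zero in both streams unless $\tau_{d_i}=|y_i|$ and $\omega(v_i)\in y_i$ for all $i$. Given $(f,y,d,v)$, this condition is determined by $z$. Suppose it holds. For $\Gamma^0$, the emission probability is $p_0=\gamma/\prod_i\pi(y_i)\in[\gamma,1/2]$, whatever $x$ is. For $\Gamma$, it is $p_0+\gamma D(v)$, where
\[
D(v)=\E\big[(g_{f,y}-g^0_y)(\omega(v_1),\dots,\omega(v_k))\ \big|\ X_{t-1}=x,\ Z^t=z\big]
\]
is computed in the stream for $\Gamma$. The divergence between the two bits is at most $\gamma^2D(v)^2/(p_0(1-p_0))\le D(v)^2$.

Fix $(f,y,d)$ with $\tau_{d_i}=|y_i|$ for all $i$. Let $V_i$ be the set of variables of $B_{\tau_{<d_i}}$ with label in $y_i$. These sets are disjoint and are determined by $z$. Given $z$, their labels are independent, with distribution $\pi_{y_i}$ on $V_i$. For each $i$, take a basis of the functions on $y_i$ consisting of the constant $1$ and of functions that are bounded by $1$ and have mean zero under $\pi_{y_i}$. Expand $g_{f,y}-g^0_y$ in the product basis. By \eqref{eq:marg}, each of its $O(1)$ terms has $j\ge2$ non-constant factors.

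Let $h=-\ln\Pr[X_{t-1}=x\mid Z^t=z]$. Apply Lemma~\ref{lem:level} to each term, in the probability space conditioned on $z$. The other $k-j$ coordinates contribute a factor of at most $N^{k-j}$. By Cauchy--Schwarz,
\[
\frac1{N^k}\sum_{v\in V_1\times\dots\times V_k}D(v)^2=O\big((h+2)^2/N^2\big).
\]
The same bound therefore holds for $\kappa(x,z)$. There are at most $2^S$ states, so $\Pr[h>S\ln2+r\mid z]\le e^{-r}$ for all $r\ge0$. Hence $\E[(h+2)^2]=O((S+1)^2)$. Summing \eqref{eq:chain} over the $T=O(N)$ steps gives $\KL(P_{T+1}\|Q_{T+1})=O((S+1)^2/N)$. Pinsker's inequality, followed by averaging over the random bits, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Choose $M$ and $\Delta$ so that Lemma~\ref{lem:value} applies to both couplings. Let $N=\lfloor n/L^M\rfloor$, leaving any extra variables unused. A correct algorithm accepts $\Phi_{\Gamma^Y}$ with probability at least $2/3-o(1)$, and $\Phi_{\Gamma^N}$ with probability at most $1/3+o(1)$. The two couplings have the same product coupling. By Lemma~\ref{lem:kl} these probabilities differ by $O((S+1)/\sqrt N)$, so $S=\Omega(\sqrt n)$.
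\end{proof}

\section{Proof of the Separation Theorems}\label{sec:sep}

In this section constraints are edges, and we write $\opt$ for $\opt(\Phi)$. For an edge $e$ and an endpoint $v$, let $\Fut(e,v)$ consist of $e$ and all later edges at $v$.

\subsection{A Streaming Algorithm for Colored Clustering}

Let $R=\lceil\log_2q\rceil$, $K_r=2^{R-r}$ and $\delta=1/(4K_0)$. We define weights $w_r(e)\in[0,1]$ for $0\le r\le R$, starting from $w_0=1$. Given $w_r$, put
\[
A_r(e,v)=\E_{e'\in\Fut(e,v)}[w_r(e')],\qquad
B_r(e,v)=\E_{e'\in\Fut(e,v)}\big[w_r(e')\cdot\one[e'\text{ has the color of }e]\big].
\]
Let $G_r(e,v)$ be the point of $[0,1]$ nearest to $(K_{r+1}B_r(e,v)-A_r(e,v))/\delta$. For $e=(u,v)$, set
\[
w_{r+1}(e)=w_r(e)\,G_r(e,u)\,G_r(e,v).
\]
Since $K_R=1$ and $B_r\le A_r$, we have $w_R=0$. Let $\bar w_r$ be the average of $w_r$ over all edges, and let $\deg_r(v)=\sum_{e\ni v}w_r(e)$. The algorithm estimates
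\[
W=\max_{0\le r<R}\ \bar w_r/K_r .
\]
Note that $W\ge1/K_0=4\delta$.

\begin{lemma}\label{lem:upper}
$\opt\le(4R+1)W$.
\end{lemma}
\begin{proof}
Fix an optimal coloring $x$, a round $r<R$ and a vertex $v$. Consider the edges $e$ at $v$ that have color $x_v$ and $G_r(e,v)<1$. If $e$ is the earliest, they all lie in $\Fut(e,v)$. So their total weight under $w_r$ is at most
\[
|\Fut(e,v)|\,B_r(e,v)\le|\Fut(e,v)|\,\frac{A_r(e,v)+\delta}{K_{r+1}}\le\frac{\deg_r(v)+\delta\deg_0(v)}{K_{r+1}}.
\]
A satisfied edge loses weight in round $r$ only if it is counted here at one of its endpoints. Summing over $v$, the satisfied edges lose at most $2m(\bar w_r+\delta)/K_{r+1}$ in total. Every edge starts with weight $1$ and ends with weight $0$. As $K_r=2K_{r+1}$ and $\sum_{r<R}1/K_r<1$,
\[
\opt\le4\sum_{r<R}\frac{\bar w_r+\delta}{K_r}\le4RW+4\delta\le(4R+1)W.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:lower}
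$\opt\ge W/32$.
\end{lemma}
\begin{proof}
Let $r$ attain the maximum defining $W$. If $r=0$, then $\opt\ge1/q\ge W$. Otherwise maximality gives $\bar w_{r-1}\le2\bar w_r$.

Call $e$ \emph{late at $v$} if the weight of $\Fut(e,v)$ under $w_{r-1}$ is below $\deg_{r-1}(v)/8$. The edges that are late at $v$ have total weight at most $\deg_{r-1}(v)/8$. So the edges that are late somewhere have $w_{r-1}$-weight at most $2m\bar w_{r-1}/8\le m\bar w_r/2$. Since $w_r\le w_{r-1}\le1$, at least $m\bar w_r/2$ edges have $w_r>0$ and are late at neither end. Call them \emph{good}.

Let $\phi_v(\sigma)$ be the fraction of $\deg_{r-1}(v)$ that comes from edges of color $\sigma$. If this degree is zero, let $\phi_v$ be uniform. At each endpoint $v$ of a good edge $e$ of color $\sigma$, we have $B_{r-1}(e,v)>A_{r-1}(e,v)/K_r$. As $e$ is not late, $\phi_v(\sigma)\ge1/(8K_r)$.

We round as in \cite{KT}. Draw a sequence of independent uniform pairs $(\sigma,\theta)\in[q]\times[0,1]$, and give $v$ the color of the first pair with $\theta<\phi_v(\sigma)$. Consider the first pair accepted by at least one of $u$ and $v$. It has color $\sigma$ and is accepted by both with probability
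\[
\frac{\min(\phi_u(\sigma),\phi_v(\sigma))}{\sum_{\sigma'}\max(\phi_u(\sigma'),\phi_v(\sigma'))}\ge\frac12\min(\phi_u(\sigma),\phi_v(\sigma)).
\]
Each good edge is thus satisfied with probability at least $1/(16K_r)$, and $\opt\ge\bar w_r/(32K_r)$.
\end{proof}

\begin{lemma}\label{lem:estimate}
For every $r\le R$ and $\eta>0$, there is a procedure that starts when an edge $e$ arrives, uses $O_{q,\eta}(\log n)$ space, and at the end of the stream outputs a number in $[0,1]$ whose expected distance from $w_r(e)$ is at most $\eta$.
\end{lemma}
\begin{proof}
We use induction, the case $r=0$ being trivial. To estimate $w_{r+1}(e)$, run the procedure for $w_r(e)$ with error $\eta'$. For each endpoint $v$, also keep $J$ independent reservoir samples from $\Fut(e,v)$. Whenever an arriving edge $e'$ enters a reservoir, start a fresh procedure for $w_r(e')$ with error $\eta'$, and discard the one belonging to the edge it replaces.

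At the end, the reservoirs hold independent uniform elements of $\Fut(e,v)$, with their colors and estimated weights. Averaging gives $A_r(e,v)$ and $B_r(e,v)$ with expected error at most $\eta'+J^{-1/2}$. The weight $w_{r+1}(e)$ is an $O(K_0/\delta)$-Lipschitz function of these four numbers and $w_r(e)$. So constants $\eta'$ and $J$ depending on $q$ and $\eta$ suffice. At any time we run at most $2J+1$ procedures of the previous round. Rounding all probabilities and outputs to $O(\log n)$ bits adds negligible error.
\end{proof}

To prove part 1 of Theorem~\ref{thm:cluster}, keep $O_q(1)$ reservoir samples from the whole stream, and run these procedures on each. With a small enough $\eta$, Markov's inequality shows that with probability $2/3$ we know every $\bar w_r$ to within $1/(2K_0)\le W/2$. This gives $\widehat W\in[W/2,3W/2]$. By Lemmas~\ref{lem:upper} and~\ref{lem:lower}, the output $\widehat W/48$ lies between $\opt/(96(4R+1))$ and $\opt$.

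\subsection{The Hard Instances for Colored Clustering}

\subsubsection*{Streaming}
Now let $R=\lfloor\log_2q\rfloor$. Take $\Omega=[2^R]$ with the uniform distribution, and let the nodes be the dyadic intervals. Put $Z=\sum_{j=1}^R2^j$. To sample from $\Lambda$, choose $j\in[R]$ with probability $2^j/Z$, then a uniform node $y$ of size $2^j$, then a uniform $\sigma\in y$. The outcome is $(f_\sigma,y,y)$.

In both couplings, $\omega_1$ is uniform in $y$ and independent of $\sigma$. In $\Gamma^Y$ we set $\omega_2=\omega_1$. The identity map as $\psi$ gives
\[
\val(\Gamma^Y)\ge\sum_{j=1}^R\frac{2^j}{Z}\cdot2^{-j}=\frac RZ .
\]
In $\Gamma^N$ we take $\omega_2$ uniform in the half of $y$ that does not contain $\omega_1$. Fix $\psi$, and sample $x_i\sim\psi(\omega_i)$. Averaging over $\sigma$, the value of $\psi$ is $\frac1Z\sum_j\Pr[x_1=x_2\in y\mid j]$. If $x_1=x_2\in y$, then for one of the two indices $i$, the points $x_i$ and $\omega_i$ lie in different halves of $y$. For uniform $\omega\in\Omega$ and $x\sim\psi(\omega)$, let $p_j$ be the probability that $x\in\Omega$ and the smallest node containing $x$ and $\omega$ has size $2^j$. Then $\Pr[x_1=x_2\in y\mid j]\le2p_j$, and $\sum_jp_j\le1$. So $\val(\Gamma^N)\le2/Z$. Theorem~\ref{thm:tree} gives part 2 of Theorem~\ref{thm:cluster}.

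\subsubsection*{Sketching}
Choose distinct colors $\sigma,\sigma'$ uniformly, and use the predicate $f_\sigma$. Under $\cD^Y$, let $a$ be $(\sigma,\sigma)$ or $(\sigma',\sigma')$ with equal probability. Under $\cD^N$, let it be $(\sigma,\sigma')$ or $(\sigma',\sigma)$. The marginals agree, and $\E_{\cD^Y}[f(a)]=1/2$. Under $\cD^N$, the constraint is satisfied only if the sample from $\psi(\sigma')$ equals $\sigma$, which has probability at most $1/(q-1)$. This is a $(1/2,1/(q-1))$-pair. Theorem~\ref{thm:cgsv} gives part 3, which is vacuous for $q\le3$. \qed

\subsection{Approximation Resistance}

\begin{proof}[Proof of Theorem~\ref{thm:resist}]
Let $r=10^4$. Let $\Sigma$ be the disjoint union of $\Sigma_1$ and $\Sigma_2$, of sizes $r^2/2+1$ and $r$. For distinct $\sigma,\sigma'\in\Sigma_1$ and any $\beta,\beta'\in\Sigma_2$, the family $\cF$ has a predicate accepting exactly $(\sigma,\sigma')$, $(\sigma',\sigma)$ and $(\beta,\beta')$. A random assignment from $\Sigma_2$ shows that $\rho(\cF)\ge r^{-2}$.

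Choose the four parameters uniformly. Under $\cD^Y$ let $a$ be $(\sigma,\sigma')$ or $(\sigma',\sigma)$, and under $\cD^N$ let it be $(\sigma,\sigma)$ or $(\sigma',\sigma')$, with equal probability. The marginals agree, and $\cD^Y$ has value $1$. For $\cD^N$, condition on $a=(\sigma,\sigma)$. Suppose $\psi(\sigma)$ puts mass $p$ on $\sigma$, mass $p'$ on the rest of $\Sigma_1$, and mass $p''$ on $\Sigma_2$. The constraint is satisfied with probability
\[
\frac{2pp'}{r^2/2}+\frac{(p'')^2}{r^2}\le\frac{(p+p')^2+(p'')^2}{r^2}\le\frac1{r^2}.
\]
So this is a $(1,r^{-2})$-pair. By Theorem~\ref{thm:cgsv}, $\rho(\cF)=r^{-2}$ and $\cF$ is resistant for sketching.

For the algorithm, the \emph{list} of an edge at an endpoint is the set of three values that its accepted pairs give to that endpoint. Call a value \emph{heavy} at $(e,v)$ if it is in the list at $v$ of at least $1/16$ of the edges of $\Fut(e,v)$. Call $e$ \emph{good} if some accepted pair has both values heavy at their endpoints. Let $W$ be the fraction of good edges. Eight counters decide whether a sampled edge is good, so $O(\log n)$ space suffices to distinguish $W\ge3/8$ from $W<1/4$.

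Fix an optimal assignment $x$. Consider the edges $e$ at $v$ whose list contains $x_v$, but for which $x_v$ is not heavy at $(e,v)$. Looking at the earliest one shows that there are at most $\deg(v)/16$ of them. Hence $\opt\le W+1/8$, and $\opt\ge1/2$ implies $W\ge3/8$.

Conversely, give each $v$ independently a random value from the list of a random edge at $v$. All but $m/8$ edges have $|\Fut(e,v)|\ge\deg(v)/16$ at both ends. For such an edge, a heavy value is chosen with probability at least $1/(3\cdot16^2)=1/768$. So $\opt\ge(W-1/8)/768^2$, and $W\ge1/4$ implies $\opt>2\cdot10^{-7}$.
\end{proof}

\section{Proof of the Boolean Theorems}\label{sec:bool}

\subsection{A Measure on Alternating Runs}

\begin{lemma}\label{lem:runs}
Let $f:\pmone^k\to\{0,1\}$ and $\mu\in(0,1)$. Let $\cD^Y,\cD^N$ be distributions on $\pmone^k$ with the same means $\mu_1,\dots,\mu_k$, where each $|\mu_i|\in\{\mu,1\}$. Put
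\[
c=\E_{a\sim\cD^Y}[f(a)],\qquad s=\max_{t\in[-1,1]}\ \E_{a\sim\cD^N}[f(ta)].
\]
Then for every $\eps>0$, every streaming algorithm for $\Gap(\cF_f)_{c-\eps,s+\eps}$ needs $\Omega(\sqrt n)$ space.
\end{lemma}
\begin{proof}
Put $p=(1+\mu)/2$ and $\theta=(1-p)/p\in(0,1)$. For a large integer $J$, let $\Omega=[J+1]$ and
\[
\pi(h)=(1-\theta)\theta^{h-1}\ \ (h<J),\qquad\pi(J)=p\,\theta^{J-1},\qquad\pi(J+1)=(1-p)\theta^{J-1}.
\]
The nodes are the singletons and the sets $Y_j=\{j,\dots,J+1\}$ for $j\in[J]$. Under $\pi_{Y_j}$, the difference $h-j$ is even with probability $p$. This is clear for $j=J$, and follows for smaller $j$ by induction, since $(1-\theta)+\theta(1-p)=p$.

To sample from $\Lambda$, choose independent uniform $j_1,\dots,j_k\in[J]$. Let $y_i=Y_{j_i}$ if $|\mu_i|=\mu$, and $y_i=\{j_i\}$ if $|\mu_i|=1$. The predicate is $f(b_1x_1,\dots,b_kx_k)$, with $b_i=\mathrm{sign}(\mu_i)(-1)^{j_i}$. Write $z(h)=(-1)^h$. In both cases $b_iz(h)$ has mean $\mu_i$ under $\pi_{y_i}$.

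For $\cD\in\{\cD^Y,\cD^N\}$, define a coupling as follows. Sample $a\sim\cD$, independently of the $j_i$. Then sample each $\omega_i$ independently from $\pi_{y_i}$ conditioned on $b_iz(\omega_i)=a_i$. Since $a_i$ has mean $\mu_i$, the label $\omega_i$ has distribution $\pi_{y_i}$ given all the nodes. Call the two couplings $\Gamma^Y$ and $\Gamma^N$.

\emph{Completeness.} The rounding $\psi=z$ makes the literals equal to $a$. So $\val(\Gamma^Y)\ge c$.

\emph{Soundness.} We claim that, given $a$, each $\omega_i$ is within total variation distance $O_\mu(1/J)$ of uniform on $[J]$. If $|\mu_i|=1$, it is exactly uniform. Otherwise $a_i$ fixes the parity of $\omega_i-j_i$. Let $G\ge0$ be geometric with ratio $\theta$, conditioned on that parity, and independent of $j_i$. Before conditioning, it is even with probability $1/(1+\theta)=p$. So $\omega_i$ and $j_i+G$ can be coupled to agree whenever $j_i+G<J$. This fails with probability at most $(\E G+1)/J$. Also, $j_i+G$ is within distance $\E G/J$ of uniform on $[J]$. This proves the claim.

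Fix a rounding function, and write its mean at label $h$ as $z(h)t(h)$, with $t(h)\in[-1,1]$. The $i$th literal then has mean $a_it(\omega_i)$. Given $a$, the pairs $(j_i,\omega_i)$ are independent. By multilinearity, the value of the rounding is
\[
\E_{a\sim\cD^N}\big[f(a_1t_1,\dots,a_kt_k)\big],\qquad\text{where }t_i=\E[t(\omega_i)\mid a].
\]
By the claim, each $t_i$ is within $O_\mu(1/J)$ of $\bar t=\frac1J\sum_{h\le J}t(h)$, which does not depend on $i$ or $a$. Hence $\val(\Gamma^N)\le s+O_\mu(k/J)$. Take $J$ large and apply Theorem~\ref{thm:tree}.
\end{proof}

\subsection{Symmetric Predicates}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Fix a sign vector $b$ for each member of $\cF_f$. Take a $(c,s)$-pair, and replace each outcome $(b,x)$ by the vector of literals $a=(b_1x_1,\dots,b_kx_k)$. This gives distributions $\cD^Y,\cD^N$ on $\pmone^k$ with the same means, and $\E_{\cD^Y}[f(a)]\ge c$. Using the map $\psi$ that sends $x$ to a bit with mean $tx$, we get $\E_{\cD^N}[f(ta)]\le s$ for all $t\in[-1,1]$.

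Apply a uniformly random element of the transitive group to the coordinates. This preserves all three properties and makes the $k$ means equal. If the common mean is non-zero, apply Lemma~\ref{lem:runs}. If it is zero, first mix both distributions with the all-ones vector, giving it weight $\eps/2$. This changes $c$ and $s$ by at most $\eps/2$.
\end{proof}

For Max-3AND the distributions are as follows. Under $\cD^Y$, all literals are true with probability $2/3$, and otherwise all are false. Under $\cD^N$, one uniformly chosen literal is false. All the means are $1/3$. We get $c=2/3$ and $s=\max_{x\in[0,1]}x^2(1-x)=4/27$, whose ratio is $2/9$.

\subsection{Monarchy}

Here we arrange an exact cancellation at every Fourier level, as in \cite{KTW}.

\begin{proof}[Proof of Theorem~\ref{thm:mon}]
Negating the first argument of monarchy does not change the CSP, and gives the predicate
\[
f(x)=\frac{1-x_1}2+\prod_{i}\frac{1+x_i}2-\prod_i\frac{1-x_i}2
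=\frac12-\frac{x_1}2+2^{1-k}\sum_{|S|\text{ odd}}\ \prod_{i\in S}x_i .
\]
A random assignment has value $1/2$, so it suffices to apply Lemma~\ref{lem:runs} with $c=1$ and $s=1/2$. Let
\[
\mu=\frac1{2^{k-2}-k+1},\qquad\kappa=\frac{1+(k-1)\mu}k=\frac{2^{k-2}\mu}k .
\]
For $k\ge5$ we have $0<(k-1)\mu\le1$, and so $\kappa\le2/k$. Both distributions will have $a_2=1$ always, and mean $\mu$ in every other coordinate.

Under $\cD^Y$, the coordinates other than $a_2$ are all $+1$ with probability $(1+\mu)/2$, and are otherwise all $-1$. Both outcomes satisfy $f$, so $c=1$.

Write $\Sigma a=a_1+\dots+a_k$. We first define a permutation-invariant distribution $\nu$. Give each $a$ the mass $2^{1-k}\kappa\max(\Sigma a,0)$. This uses total mass $\kappa\E|\Sigma a|\le\kappa\sqrt k<1$, where the expectation is over uniform $a$. Spread the remaining mass uniformly over the strings with $|\Sigma a|=k-2$. Then
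\[
\nu(a)-\nu(-a)=2^{1-k}\kappa\,\Sigma a .
\]
So for odd $|S|$, the moment $\E_\nu[\prod_{i\in S}a_i]$ equals $\kappa$ if $|S|=1$, and is zero otherwise.

The all-$(-1)$ string has no mass under $\nu$. We can therefore define $\cD^N$ by sampling from $\nu$, and then choosing a uniform string that has the same sum and has $a_2=1$. This preserves the expectation of every symmetric polynomial. In particular $\E[\Sigma a]=k\kappa=1+(k-1)\mu$, so the coordinates other than $a_2$ have mean $\mu$. In $\E_{\cD^N}[f(ta)]$, every level above the first vanishes. What is left is
\[
\frac12-\frac{t\mu}2+2^{1-k}\,t\,k\kappa=\frac12\qquad\text{for all }t.
\]
Thus $s=1/2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMS} N.~Alon, Y.~Matias and M.~Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.}, 1999.
\bibitem{Angel} E.~Angel, E.~Bampis, A.~Kononov, D.~Paparas, E.~Pountourakis and V.~Zissimopoulos. Clustering on $k$-edge-colored graphs. \emph{Discrete Appl. Math.}, 2016.
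\bibitem{ABF} A.~Azarmehr, S.~Behnezhad and S.~Ferrante. Single-pass streaming CSPs via two-tier sampling. arXiv:2604.01575, 2026.
\bibitem{BHP} J.~Boyland, M.~Hwang, T.~Prasad, N.~Singer and S.~Velusamy. On sketching approximations for symmetric Boolean CSPs. \emph{APPROX}, 2022.
\bibitem{CGSSV} C.-N.~Chou, A.~Golovnev, A.~Shahrasbi, M.~Sudan and S.~Velusamy. Sketching approximability of (weak) monarchy predicates. \emph{APPROX}, 2022.
\bibitem{CGSV} C.-N.~Chou, A.~Golovnev, M.~Sudan and S.~Velusamy. Sketching approximability of all finite CSPs. \emph{J. ACM} 71(2), 2024. arXiv:2105.01161.
\bibitem{CGV} C.-N.~Chou, A.~Golovnev and S.~Velusamy. Optimal streaming approximations for all Boolean Max-2CSPs and Max-$k$SAT. \emph{FOCS}, 2020.
\bibitem{CJMM} G.~Cormode, H.~Jowhari, M.~Monemizadeh and S.~Muthukrishnan. The sparse awakens: streaming algorithms for matching size estimation in sparse graphs. \emph{ESA}, 2017.
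\bibitem{FMW} Y.~Fei, D.~Minzer and S.~Wang. Near-optimal space lower bounds for streaming CSPs. arXiv:2604.01400, 2026.
\bibitem{GKKRW} D.~Gavinsky, J.~Kempe, I.~Kerenidis, R.~Raz and R.~de~Wolf. Exponential separation for one-way quantum communication complexity, with applications to cryptography. \emph{SIAM J. Comput.}, 2008.
\bibitem{GMR} V.~Guruswami, R.~Manokaran and P.~Raghavendra. Beating the random ordering is hard: inapproximability of maximum acyclic subgraph. \emph{FOCS}, 2008.
\bibitem{GVV} V.~Guruswami, A.~Velingker and S.~Velusamy. Streaming complexity of approximating Max 2CSP and Max Acyclic Subgraph. \emph{APPROX}, 2017.
\bibitem{KKP} J.~Kallaugher, M.~Kapralov and E.~Price. The sketching complexity of graph and hypergraph counting. \emph{FOCS}, 2018.
\bibitem{KP} J.~Kallaugher and E.~Price. Separations and equivalences between turnstile streaming and linear sketching. \emph{STOC}, 2020.
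\bibitem{KKS} M.~Kapralov, S.~Khanna and M.~Sudan. Streaming lower bounds for approximating MAX-CUT. \emph{SODA}, 2015.
\bibitem{KTW} S.~Khot, M.~Tulsiani and P.~Worah. A characterization of approximation resistance. arXiv, 2013. Also: A characterization of strong approximation resistance, \emph{STOC}, 2014.
\bibitem{KT} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. \emph{J. ACM}, 2002.
\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{PR} M.~Parnas and D.~Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. \emph{Theoret. Comput. Sci.}, 2007.
\bibitem{Singer} N.~G.~Singer. Nine lower bound conjectures on streaming approximation algorithms for CSPs. arXiv:2510.10714, 2025.
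\bibitem{STV} N.~G.~Singer, M.~Tulsiani and S.~Velusamy. Optimal single-pass streaming lower bounds for approximating CSPs. arXiv:2604.08731, 2026.
\end{thebibliography}

\end{document}
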